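\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathscr L}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[KPZ exponents in high dimension]{The Kardar-Parisi-Zhang equation at arbitrary disorder:
the exponents in dimension $d$ are $O(d^{-1}\log d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

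\begin{abstract}
Let $h$ solve the Kardar-Parisi-Zhang equation on $\R^d$ with a Gaussian noise that is white in time
and mollified in space. For $d\ge3$ and small disorder, the fluctuations of $h$ are bounded and
asymptotically Gaussian. For large disorder they are expected to grow like a power of time, with an
exponent that is predicted to decay like $1/d$. We prove the upper bound in this prediction up to a
logarithm. There is a universal constant $C_0$ such that, with $\chi_d=C_0\,d^{-1}\log d$, for all
large $d$ and \emph{every} disorder strength, $h(t,x)$ is exponentially concentrated on the scale
$t^{\chi_d}$. Moreover, height differences at distance $r$ are $O(r^{2\chi_d})$ uniformly in time, and
the directed polymer has mean square displacement $O(t^{1+\chi_d})$.
\end{abstract}

\maketitle

\section{Introduction and background.}

Let $\xi$ be a space-time white noise on $\R\times\R^d$, with law $\IP$ and expectation $\E$. Let
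$\phi\ge0$ be smooth and radial, with integral one and support in $B(0,\frac12)$. Then
$V=\phi\star\phi$ is non-negative and vanishes outside the unit ball. Our subject is the
Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}
\begin{equation}\label{KPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2-\tfrac12\beta^2V(0)+\beta\,\phi\star\xi,
\qquad h(0,\cdot)=h_0,
\end{equation}
with disorder $\beta>0$. For a time interval $I$ and a continuous path $W$, put
\[
\Phi_I(W)=\exp\Big\{\beta\int_I\int_{\R^d}\phi(W_s-y)\,\xi(s,y)\dd y\dd s-\tfrac12\beta^2V(0)|I|\Big\}.
\]
The Cole-Hopf transform, the Feynman-Kac formula and time reversal show that, for each $t$, the field
$h(t,\cdot)$ has the law of
\begin{equation}\label{FK}
x\longmapsto\log E_x\big[\Phi_{[0,t]}(W)\,\e^{h_0(W_t)}\big],
\end{equation}
where $W$ is a Brownian motion started at $x$. When $h_0=0$ this is the free energy
$\log\mathscr Z_t(x)$ of the continuous directed polymer. We write $E_{0,\beta,t}$ for the expectation
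under the polymer measure $\Phi_{[0,t]}\dd P_0/\mathscr Z_t(0)$.

For $d\ge3$ the martingale $\mathscr Z_t(x)$ has a positive limit below a threshold $\beta_c\in(0,\infty)$
and tends to zero above it \cite{MSZ}. For small $\beta$, Comets, Cosco and Mukherjee \cite{CCM} found
the rate at which $h$ approaches its stationary version and identified the error as a Gaussian free
field evolved by the heat equation. Edwards-Wilkinson limits were obtained in \cite{MU,DGRZ}, and in the
whole $L^2$ region in \cite{CNN,LZ}. For lattice polymers the size of the fluctuations is now known
throughout weak disorder \cite{J,JL}.

Much less is known for $\beta>\beta_c$. There one expects
\[
|h(t,0)-\E h(t,0)|\approx t^{\chi(d)},\qquad |h(t,x)-h(t,0)|\approx|x|^{\alpha(d)}\ \ (t\to\infty),
\qquad |W_t|\approx t^{\zeta(d)},
\]
with $2\zeta=1+\chi$ and $\alpha=\chi/\zeta$. The solution on a tree \cite{DS} suggests that $\chi=0$
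and $\zeta=\frac12$ at $d=\infty$. The formulas proposed for finite $d$, such as $\chi=1/(2d+1)$ \cite{WK}
and $\chi=1/(d+2)$ \cite{KK}, decay like $1/d$, and so does the real space renormalization prediction of
\cite{CGMMP}. Other arguments predict that $\chi$ vanishes above a finite dimension \cite{LK,CM}.

On the rigorous side, Gaussian concentration gives $\chi\le\frac12$, and hence $\zeta\le\frac34$
\cite{M}. The method of \cite{BKS} saves a logarithm in the variance; see \cite{AZ} for polymers. For
rotationally invariant first-passage percolation that barrier was recently passed by multiscale
arguments \cite{BSS}; see also \cite{AB}. Wandering exponents are computed in \cite{BK} for a mean-field
polymer, in which the dimension is sent to infinity first. We know of no published estimate in finite
dimension that bears on the $1/d$ prediction.

The purpose of this article is to show that, for every $\beta$, the three quantities $\chi$, $\alpha$ and
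$\zeta-\frac12$ are at most $Cd^{-1}\log d$.

\section{Main results.}

The letters $c,C$ denote positive \emph{universal} constants. Constants $c',C'$ may depend on $d,\beta,\phi$
and on the bound imposed on $h_0$. There are universal constants $C_0$ and $d_0$ such that the next three
theorems hold for all $d\ge d_0$ and all $\beta>0$, with
\[
\chi_d=C_0\,\frac{\log d}{d}.
\]

\begin{theorem}[Fluctuations of the height]\label{th:h}
Let $h_0$ be deterministic and continuous, with at most linear growth. Then for all $t\ge1$,
\[
\E\exp\Big\{c'\,t^{-\chi_d}\,\big|h(t,0)-\E h(t,0)\big|\Big\}\le2 .
\]
In particular $\Var h(t,0)\le C't^{2\chi_d}$.
\end{theorem}

\begin{theorem}[Roughness, uniformly in time]\label{th:rough}
Let $h_0=0$. Then for all $|x|\ge1$,
\[
\sup_{t>0}\ \E\,|h(t,x)-h(t,0)|\le C'|x|^{2\chi_d/(1+\chi_d)} .
\]
\end{theorem}

\begin{theorem}[Wandering of the polymer]\label{th:wander}
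For all $t\ge1$ we have $\E\,E_{0,\beta,t}\big[|W_t|^2\big]\le C't^{1+\chi_d}$.
\end{theorem}

\begin{rem}
The solution $h_\varepsilon(t,x)$ studied in \cite{CCM} has the law of $h(t/\varepsilon^2,x/\varepsilon)$
with $h_0=0$. Its fluctuations are therefore $O(\varepsilon^{-2\chi_d})$, on either side of $\beta_c$.
\end{rem}

\begin{rem}
We prove upper bounds only, so the existence of a finite upper critical dimension is not decided here.
The constants $C_0$ and $d_0$ are large. The factor $\log d$ is lost in Lemma \ref{lem:base}, and we do
not expect it to be necessary.
\end{rem}

\subsection{On the method of proof.}
For a partition function $Z$ and a small $m>0$, we tilt the law of the noise to
$\dd\Q=Z^m\dd\IP/\E[Z^m]$. If $\log(\dd\Q/\dd\IP)$ is typically bounded, then $\log Z$ fluctuates by
$O(1/m)$. We show that a bound of this kind survives when the length of the polymer is multiplied by
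$\e^{cd}$ and $m$ is divided by $d^4$.

\smallskip\noindent{\bf Step 1:} Let $\sL_J$ be the log-likelihood ratio of the noise in a time interval
$J$, given the noise outside $J$. Removing a piece from one end of $J$ lowers $\sL_J$ by some amount $A$.
We resample the noise in what remains of $J$ and draw a second polymer, called a replica. If polymer and
replica do not meet on the removed piece, then $A$ has an exponential tail.

\smallskip\noindent{\bf Step 2:} The same is true if the polymer stays, on the removed piece, in a
prescribed set of small volume.

\smallskip\noindent{\bf Step 3:} Suppose that the polymer meets replicas on both the left and the right
part of an interval. Then each part of the noise locates the polymer without help from the other. The two
locations are correlated in all $d$ coordinates. This forces a likelihood ratio $\e^{cd}$, unless the
location lies in a set of small volume as in Step 2.

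\smallskip\noindent{\bf Step 4:} Hence, while $\sL_J$ is below a small multiple of $d$, one of the two
ends of $J$ can be cut off at cost $O(1)$. So $\sL_J$ grows only by an additive constant when $|J|$ is
doubled, and this can be iterated $cd$ times.

\smallskip
Several tools are borrowed. Fractional moments and the stochastic calculus of partition functions are
standard for polymers (for the latter see \cite{CCM}), as is shear invariance (see \cite{BL}). We use a
convexity theorem of Chen \cite{Chen}. Step 1 rests on Kahane's inequality \cite{K}, which plays the role
of the van den Berg-Kesten inequality; a different positive temperature version of the latter, for $d=1$,
is in \cite{GHZ}. Step 2 uses Nash's splitting in Fourier space \cite{N}.

\medskip\noindent{\it Organization of the article:} Section \ref{sec:red} derives the three theorems from
Proposition \ref{prop:main}. Section \ref{sec:tilt} reduces that proposition to Proposition
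\ref{prop:key}, whose proof occupies Section \ref{sec:key}.

\section{Confined polymers and proof of the main results.}\label{sec:red}

\subsection{Boundary conditions.}
Let $\rho(t,x)$ be the standard heat kernel. A \emph{bridge mixture} on $I=[s,s']$ is a probability
measure $\sP$ under which $(W_s,W_{s'})$ has some law $\vartheta$, and $W$ is a Brownian bridge given its
endpoints. It is \emph{Markov} if
$\vartheta(\mathrm dx,\mathrm dy)=\rho(s'-s,y-x)\vartheta_1(\mathrm dx)\vartheta_2(\mathrm dy)$ for some
$\sigma$-finite measures $\vartheta_1,\vartheta_2$. It is \emph{$r$-confined} if it is Markov and each
marginal of $\vartheta$ is supported in some ball of radius $r$. The partition function and the polymer
measure are
\[
Z=Z(\sP)=\int\Phi_I\dd\sP,\qquad \mathrm d\mu=Z^{-1}\Phi_I\dd\sP .
\]
By Jensen's inequality $Z$ has moments of all real orders, and
\begin{equation}\label{jensen}
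\E Z=1,\qquad -\tfrac12\beta^2V(0)|I|\le\E\log Z\le0 .
\end{equation}
We shall use three facts repeatedly.

\smallskip\noindent{\it Restriction.} For an interval $J\subset I$, let $\cG_J$ be generated by the noise at
times \emph{outside} $J$. Integrating out the path outside $J$ writes $Z$ as a $\cG_J$-measurable factor
times $Z(\sP')$, where $\sP'$ is a $\cG_J$-measurable bridge mixture on $J$. It is Markov if $\sP$ is. The
factorization through a bridge mixture persists under $\cG_J$-measurable constraints on the path outside
the interior of $J$.

\smallskip\noindent{\it Shear.} Let $f:I\to\R$ be continuous, piecewise linear and zero at both ends of $I$.
Put $\ell_f(W)=\int f'\dd W\in\R^d$ and $\sigma_f^2=\int f'^2$. For $b\in\R^d$, the noise
$\xi^b(s,y)=\xi(s,y+bf(s))$ is again white, and the Cameron-Martin formula gives
\begin{equation}\label{shear}
Z(\xi^b)=Z(\xi)\,\mu\big(\e^{b\cdot\ell_f}\big)\,\e^{-|b|^2\sigma_f^2/2}.
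\end{equation}

\smallskip\noindent{\it Convexity.} Let $F$ be a convex function of a finite standard Gaussian vector, with
all exponential moments. Then $\psi(m)=m^{-1}\log\E\e^{mF}$, with $\psi(0)=\E F$, is convex on $\R$
\cite[Theorem 1]{Chen}. This extends to $F=\log Z$. Indeed, if $g_1,g_2,\dots$ are the coordinates of $\xi$
in an orthonormal basis, then $\log\E[Z\,|\,g_1,\dots,g_n]$ is convex and converges to $\log Z$, with
uniformly bounded exponential moments. Thus, for $m>0$,
\begin{equation}\label{convex}
\psi(0)-\psi(-m)\le\psi(m)-\psi(0)\le2\big(\psi(m)-\psi(m/2)\big).
\end{equation}

\begin{proposition}\label{prop:main}
There are universal constants $c_*\in(0,\frac1{10}]$ and $d_0$ with the following property. Let $d\ge d_0$
and $\beta>0$. For $m_1=m_1(d,\beta,\phi)\in(0,1)$ small enough, put
\[
\chi=\frac{4\log d}{c_*d},\qquad m(t)=m_1t^{-\chi}.
\]
Then for all $t\ge1$, and every $\sqrt{dt/m(t)}$-confined bridge mixture on an interval of length $t$,
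\begin{equation}\label{main}
\E\exp\big\{m(t)(\log Z-\E\log Z)\big\}\le\e^{d^3}.
\end{equation}
\end{proposition}

We take $C_0=8/c_*$, so that $\chi_d=2\chi$, and we take $d_0$ so large that $\chi_d\le\frac12$. In the rest
of this section we assume Proposition \ref{prop:main}.

\subsection{Proof of Theorem \ref{th:h}.}

\begin{lemma}\label{lem:general}
Let $t\ge1$. Suppose that $\nu(\mathrm dy)\propto\rho(t,y)\e^{h_0(y)}\dd y$ is a probability measure with
$R=\log\int\e^{|y|}\nu(\mathrm dy)<\infty$. Then $F=\log E_0[\Phi_{[0,t]}\e^{h_0(W_t)}]$ satisfies
\[
\log\E\,\e^{m(t)|F-\E F|}\le C'\log(2+t+R),
\]
where $C'$ does not depend on $h_0$.
\end{lemma}

\begin{proof}
Write $m=m(t)$, and add a constant to $h_0$ so that $\E\e^F=1$. Decompose $\e^F=\sum_{z\in\mathbb Z^d}Z_z$
according to the unit cube that contains $W_t$. Up to a constant factor, each $Z_z$ is a partition function
covered by \eqref{main}. Since $x\mapsto x^m$ is subadditive,
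\[
\E\e^{m(F-\E F)}\le\e^{d^3}\sum_z\e^{m(\E\log Z_z-\E F)}.
\]
By \eqref{jensen}, $\E\log Z_z-\E F\le\min\{0,\ R+\sqrt d+\frac12\beta^2V(0)t-|z|\}$. So the sum is at most
$C'(R+t+1/m)^d$. The first inequality in \eqref{convex} gives the same bound for $\E\e^{-m(F-\E F)}$.
\end{proof}

If $h_0$ grows at most linearly, then $R\le C't$. Since $m(t)/\log(2+t)\ge c't^{-\chi_d}$, Theorem \ref{th:h}
follows from \eqref{FK}, Lemma \ref{lem:general} and Jensen's inequality. \qed

\subsection{Proof of Theorem \ref{th:rough}.}
The field $h(t,\cdot)$ is smooth and stationary. Also $t\mapsto\E h(t,0)$ is non-increasing, because
$\mathscr Z_t(0)$ is a martingale. Taking expectations in \eqref{KPZ} therefore gives the standard bound
\begin{equation}\label{grad}
\E|\nabla h(t,0)|^2\le\beta^2V(0).
\end{equation}
Let $s_0=|x|^{2/(1+\chi_d)}$. For $t\le s_0$ the claim follows from Theorem \ref{th:h}, or from
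\eqref{jensen} if $t\le1$. So let $t>s_0$. Put $F(y)=\log\mathscr Z_t(y)$ and
$F_s(y)=\E[F(y)\,|\,\cG_{[0,s]}]$ for $1\le s\le t$. We first show that
\begin{equation}\label{Fs}
\E|F(y)-F_s(y)|\le C's^{\chi_d}.
\end{equation}
Given $\cG_{[0,s]}$, we have $F(y)=\log E_y[\Phi_{[0,s]}\e^{H(W_s)}]$, where $H$ is the free energy of the
time interval $[s,t]$. Let $g=\log(\rho(s,\cdot)\star\e^H)$. By \eqref{jensen}, $|g-F_s|\le C's$. Together
with \eqref{grad}, this gives $\E|g(y)-g(0)|\le C'(s+|y|)$. The measure $\nu$ of Lemma \ref{lem:general}
associated with $s$ and $H$ satisfies
\[
\log\int\e^{b\cdot y}\nu(\mathrm dy)=\tfrac12s|b|^2+g(sb)-g(0).
\]
Since $\e^{|y|}\le\sum_{j,\pm}\e^{\pm\sqrt d\,y_j}$, we get $\E R\le C's$. Now \eqref{Fs} follows from
Lemma \ref{lem:general}, applied conditionally on $\cG_{[0,s]}$, and from stationarity.

Next, shear the noise on $[0,s]$ by the displacement $r\mapsto(1-r/s)y$. This gives
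\[
F_s(y)=\E\Big[\log\int\rho(s,z-y)\,\overline Z(z)\,\e^{H(z)}\dd z\ \Big|\ \cG_{[0,s]}\Big],
\]
where $\overline Z(z)$ is the partition function of the bridge from $(0,0)$ to $(s,z)$. Hence
$F_s(y)+|y|^2/2s$ is convex in $y$. Write $\partial^rG=r^{-1}(G(rx/|x|)-G(0))$. For $r\ge|x|$, the variable
$\partial^rF_s-\partial^{|x|}F_s$ is at least $-r/2s$ by convexity, and it has mean zero by stationarity. So
its $L^1$ norm is at most $r/s$. Let $s_0\le s\le s'\le\min(2s,t)$, $G=F_s-F_{s'}$ and $r=s^{(1+\chi_d)/2}$.
With \eqref{Fs} we obtain
\[
\E|G(x)-G(0)|\le|x|\big(2r/s+C's^{\chi_d}/r\big)\le C'|x|\,s^{-(1-\chi_d)/2}.
\]
Sum this along $s_i=\min(2^is_0,t)$, note that $F_t$ is constant, and use \eqref{Fs} at $s_0$. The result is
$\E|F(x)-F(0)|\le C's_0^{\chi_d}$, as claimed. \qed

\subsection{Proof of Theorem \ref{th:wander}.}
Let $F=\log\mathscr Z_t(0)$. For Brownian motion with a free endpoint, \eqref{shear} holds with $f(s)=s$.
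Therefore $E_{0,\beta,t}[\e^{|b\cdot W_t|}]\le\e^{G}$, where
\[
G=\log2+\tfrac12t|b|^2+|F(\xi^b)-F(\xi)|+|F(\xi^{-b})-F(\xi)| .
\]
Since $y^2\le2G^2+4\e^{y-G}$ for $y\ge0$, we get $E_{0,\beta,t}[(b\cdot W_t)^2]\le2G^2+4$. Choose
$t|b|^2=t^{\chi_d}$. Then $\E G^2\le C't^{2\chi_d}$ by Theorem \ref{th:h}. Divide by $|b|^2$ and sum over the
coordinate directions. \qed

\section{The tilted noise and proof of Proposition \ref{prop:main}.}\label{sec:tilt}

Let $L=\e^{c_*d}$. For $1\le t\le100L$, the bound \eqref{main} follows from \eqref{jensen} once $m_1$ is
small. We now fix $t>100L$ and assume \eqref{main} for all lengths in $[1,t_0]$, where $t_0=t/L$. By
induction it suffices to deduce \eqref{main} for the length $t$.

From here on $m=m(t)$. Note that $m\le m_1$ and $t\le m^{-1/\chi}$. We fix a $\sqrt{dt/m}$-confined mixture
$\sP$ on $[0,t]$, with partition function $Z$ and polymer measure $\mu$. Subtracting an affine function of
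time from the path, and shearing the noise accordingly, preserves the Markov form of $\sP$ and the law of
$Z$. So we may assume that both confining balls are centered at the origin.

Let $\Q$ be the law under which $\xi$ has density $Z^m/\E[Z^m]$ with respect to $\IP$ and, given $\xi$, a
path $X$ has law $\mu$. For an interval $J\subset[0,t]$ put
\[
\sL_J=m\log Z-\log\E[Z^m\,|\,\cG_J].
\]
Under $\Q$ and given $\cG_J$, the noise in $J$ has density $\e^{\sL_J}$ with respect to white noise.

\begin{lemma}\label{lem:han}
Let $J'\subset J$, let $J_1,J_2$ be adjacent intervals, and let $x\ge0$. Then
\[
\Q(\sL_{J'}\ge\sL_J+x)\le\e^{-x},\qquad \Q(\sL_{J_1\cup J_2}\ge\sL_{J_1}+\sL_{J_2}+x)\le\e^{-x}.
\]
\end{lemma}

\begin{proof}
Conditioning on $\cG_{J'}$ shows that $\E_\Q\e^{\sL_{J'}-\sL_J}=1$. Given $\cG_{J_1\cup J_2}$, the variables
$\E[Z^m|\cG_{J_1}]$ and $\E[Z^m|\cG_{J_2}]$ are independent under $\IP$. Hence
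$\E_\Q\e^{\sL_{J_1\cup J_2}-\sL_{J_1}-\sL_{J_2}}=1$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:osc}
If $f$ is supported in $J$ and $b$ is $\cG_J$-measurable, then
\begin{equation}\label{subg}
\E_\Q\big[\mu(\e^{b\cdot\ell_f})^m\,\big|\,\cG_J\big]=\e^{m|b|^2\sigma_f^2/2}.
\end{equation}
Moreover, with $\osc_JX=\sup_{s,s'\in J}|X_s-X_{s'}|$, there is a universal $C_1\ge1$ such that
\begin{equation}\label{osc}
\Q\big(\osc_JX>C_1\sqrt{x|J|/m}\big)\le\e^{-x}\qquad\text{for all }J\subset[0,t]\text{ and }x\ge d .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{subg}, raise \eqref{shear} to the power $m$ and integrate over the noise in $J$. By Jensen's
inequality it follows that, for deterministic $b$,
\[
\E_\Q\e^{b\cdot\ell_f(X)}\le\E_\Q\big[\mu(\e^{b\cdot\ell_f/m})^m\big]=\e^{|b|^2\sigma_f^2/2m}.
\]
The increments of $B_s=X_s-X_0-\frac st(X_t-X_0)$ have the form $B_{s'}-B_s=\ell_f(X)$, with
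$\sigma_f^2\le|s'-s|$. So for a unit vector $v$, Dudley's tail bound \cite[Theorem 8.1.6]{V} gives
$\osc_J(v\cdot B)\le C\sqrt{x|J|/m}$ outside an event of probability $\e^{-3x}$. Take a union bound over a
$\frac12$-net of the sphere with at most $5^d\le\e^{2x}$ points. By confinement, the affine part of $X$
contributes at most $2\sqrt{d|J|/m}$.
\end{proof}

The induction hypothesis is used only in the next lemma.

\begin{lemma}\label{lem:base}
If $t_0/10\le|J|\le t_0$, then $\Q(\sL_J>1)\le3\e^{-d}$.
\end{lemma}

\begin{proof}
Let $m_0=m(|J|)$ and $k=m_0/m=(t/|J|)^\chi$. Then $d^4\le k\le10L$. Let $Z_{\rm in}$ be the contribution to
$Z$ of the paths that lie in the ball $B(0,(C_1+1)\sqrt{dt/m})$ at both ends of $J$. By \eqref{osc} and
Markov's inequality, $\Q(Z>2Z_{\rm in})\le2\e^{-d}$.

For large $d$, this ball can be partitioned into at most $(CL)^d\le\e^{d^2}$ cells, each contained in a ball
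of radius $\sqrt{d|J|/m_0}$. Thus $Z_{\rm in}=\sum_iZ_i$, where $i$ runs over at most $\e^{2d^2}$ pairs of
cells. Given $\cG_J$, each non-zero $Z_i$ is a constant times the partition function of a
$\sqrt{d|J|/m_0}$-confined mixture on $J$. By the induction hypothesis and Jensen's inequality,
\[
\E[Z_i^{m_0}|\cG_J]\le\e^{d^3}\exp\{m_0\E[\log Z_i|\cG_J]\}\le\e^{d^3}\,\E[Z^m|\cG_J]^k .
\]
Therefore
\[
\Q(\sL_J>1,\ Z\le2Z_{\rm in}\,|\,\cG_J)\le\e^{1-k}\,\frac{\E[(2Z_{\rm in})^{m_0}|\cG_J]}{\E[Z^m|\cG_J]^k}
\le2\e^{1-d^4+d^3+2d^2}\le\e^{-d}.\qedhere
\]
\end{proof}

Call $I\subset[0,t]$ a \emph{bulk interval} if $|I|\ge t_0/10$ and $I$ is at distance at least $|I|$ from both
$0$ and $t$. The main estimate of the article is the following.

\begin{proposition}\label{prop:key}
There are universal constants $\delta,c_2\in(0,1)$ and $C_2\ge1$, not depending on $c_*$, such that for $d$
large, $m_1$ small and every integer $k\ge0$,
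\[
P_k:=\sup\big\{\Q(\sL_I>\delta d):\ I\text{ a bulk interval},\ |I|\le(\tfrac{10}7)^kt_0\big\}
\le C_2^{\,k+1}\e^{-c_2d}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:main} (assuming Proposition \ref{prop:key})]
Choose $c_*\le\frac1{10}$ with $C_2^{3c_*}\le\e^{c_2/2}$. Every bulk interval is covered by some
$k\le3c_*d+1$, and so satisfies $\Q(\sL_I>\delta d)\le C_2^2\e^{-c_2d/2}$.

Write $t/2=2^Mt_1$ with $t_1\in(t_0/2,t_0]$. Partition $[0,t]$ into $[0,t_1]$, the intervals
$[2^it_1,2^{i+1}t_1]$ for $0\le i<M$, and their mirror images about $t/2$. There are at most $d$ intervals.
The two extreme ones are covered by Lemma \ref{lem:base}, and the others are bulk intervals. Applying the
second bound of Lemma \ref{lem:han} repeatedly with $x=d$, we find that for large $d$
\[
\Q\big(\sL_{[0,t]}\le2d^2\big)\ge\tfrac12 .
\]
Consequently, with $\psi$ as in \eqref{convex},
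\[
\exp\big\{-\tfrac m2\big(\psi(m)-\psi(m/2)\big)\big\}=\E_\Q\,\e^{-\sL_{[0,t]}/2}\ge\tfrac12\e^{-d^2}.
\]
By \eqref{convex}, $m(\psi(m)-\psi(0))\le4d^2+4\log2\le d^3$. This is \eqref{main}.
\end{proof}

\section{Proof of Proposition \ref{prop:key}.}\label{sec:key}

For an interval $J\subset[0,t]$, the \emph{replica} $Y^J$ is a path sampled from $\Q(X\in\cdot\,|\,\cG_J)$. We
realize it as a measurable function of the noise outside $J$ and of a uniform variable $\mathsf U_J$. These
auxiliary variables are independent of each other and of $(\xi,X)$, and both $\E$ and $\E_\Q$ integrate over
them. Under $\Q$ each replica has the law of $X$.

Equivalently, one obtains $Y^J$ in two stages. First draw a noise $\xi'$ that equals $\xi$ outside $J$ and has
density $Z(\xi')^m/\E[Z^m|\cG_J]$ inside $J$. Then draw a path from the polymer measure of $\xi'$.

Two paths $W,W'$ \emph{meet} on a time interval $D$ if $|W_s-W'_s|\le1$ for some $s\in D$.

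\subsection{Pieces on which the replica is avoided.}
We use Kahane's inequality \cite{K} in the following form. Let $H_0,H_1$ be centered Gaussian fields on a
finite measure space, with bounded covariances $K_0\le K_1$ that agree on the diagonal. Then
$\E(\int\e^{H_1})^m\le\E(\int\e^{H_0})^m$ for $0<m<1$.

\begin{lemma}\label{lem:BK}
Let $J=J'\cup D$, where $J'$ and $D$ are adjacent intervals, and let $A=\sL_J-\sL_{J'}$. Let $\cG$ be generated
by $\cG_J$ and the auxiliary variables other than $\mathsf U_{J'}$. Let $\widetilde Z$ be the contribution to
$Z$ of a $\cG$-measurable set of paths. Let $\widehat Z$ be the contribution of those paths of this set that
do not meet $Y^{J'}$ on $D$. Then
\[
\E\big[\widehat Z^m\e^A\,\big|\,\cG\big]\le\E\big[\widetilde Z^m\,\big|\,\cG\big].
\]
\end{lemma}

\begin{proof}
We have $\e^A=\E[Z^m|\cG_{J'}]/\E[Z^m|\cG_J]$. Use the two-stage description of $Y^{J'}$, and apply Jensen's
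inequality to the second stage. The factor $\E[Z^m|\cG_{J'}]$ cancels, and the left-hand side is at most
\[
\frac1{\E[Z^m|\cG_J]}\ \E\Big[\Big(\iint\Phi_{[0,t]}(W;\xi)\,\Phi_{[0,t]}(W';\xi')\,
\sP(\mathrm dW)\,\sP(\mathrm dW')\Big)^m\,\Big|\,\cG\Big].
\]
Here $\xi'$ equals $\xi$ outside $J'$ and is an independent white noise in $J'$. The integral runs over pairs
that do not meet on $D$, with $W$ in the given set.

Now replace $\xi'$ by an independent white noise on $D$ as well. Since $V\ge0$, this lowers the covariance of
the Gaussian field indexed by the pairs $(W,W')$. It does not change the variances, because $V(W_s-W'_s)=0$
on $D$. By Kahane's inequality, applied conditionally on the noises outside $D$, the expectation can only
increase. After dropping the constraint that the paths do not meet, it factorizes as
$\E[\widetilde Z^m|\cG]\,\E[Z^m|\cG_J]$.
\end{proof}

\subsection{Pieces on which the path stays in a small set.}
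For $S\subset\R^d$, let $S^+$ be its closed $1$-neighbourhood and $|S^+|$ the volume of that set.

\begin{lemma}\label{lem:small}
Let $Z'$ be the partition function of any bridge mixture on an interval $I$. Let $D=[r,r']\subset I$ be at
distance at least $a$ from both ends of $I$. Let $S$ be a closed set with
\[
|S^+|\le\big(a/(30m)\big)^{d/2},
\]
and let $Z'_S$ be the contribution to $Z'$ of the paths with $W(D)\subset S$. Let $A$ be a function of the
noise before time $r'$ such that $\e^A$ has conditional mean one given the noise before time $r$. Then
\[
\E\big[(Z'_S)^m\,\e^{(A_+\wedge d)/512}\big]\le20\,\E[(Z')^m].
\]
The same holds with the direction of time reversed.
\end{lemma}

\begin{proof}
We may assume $Z'_S\ne0$. Let $(\mathcal F_s)$ be the filtration of the noise, and put
\[
M=\frac{(Z'_S)^m}{\E[(Z')^m]},\qquad M_s=\E[M|\mathcal F_s],\qquad \mathrm d\Q_S=M\dd\IP .
\]
The measure $\Q_S$ has mass at most one. Let $\mu_S$ be the polymer measure of $Z'_S$. By the Clark-Ocone
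formula, $M_s$ is $\E M$ times the stochastic exponential of $\iint\pi_s(y)\xi(s,y)\dd y\dd s$, where
\[
\pi_s(y)=m\beta\,M_s^{-1}\,\E\big[M\,\mu_S(\phi(W_s-y))\,\big|\,\mathcal F_s\big].
\]
We have $\pi\ge0$ and $\|\pi_s\|_2^2\le\beta^2V(0)$, and $\pi_s$ is supported in $S^+$ for $s\in D$. Let
$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(D\times\R^d)$. We claim that
\begin{equation}\label{bracket}
w:=\Q_S\big(\|\pi\|^2\ge\gamma\big)\le16\,\e^{-\gamma/64}\qquad\text{for }0<\gamma\le d .
\end{equation}

\smallskip\noindent{\it A random shear hardly changes $\pi$.}
Let $f=\sqrt a$ on $D$, and let $f$ decrease linearly to zero at the ends of $I$. Then $\sigma_f^2\le2$. Let
$b$ be an independent centered Gaussian vector with covariance $\frac{\gamma}{64dm}\mathrm{Id}$. Define
$M^b$ and $\pi^b$ like $M$ and $\pi$, with the \emph{unrestricted} partition function $Z'(\xi^b)$ in place of
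$Z'_S$. By \eqref{shear} and Jensen's inequality,
\[
M^b\ge M\exp\{m\,b\cdot\mu_S(\ell_f)-m|b|^2\}.
\]
Given $\xi$, the event $\{b\cdot\mu_S(\ell_f)\ge0,\ m|b|^2\le\gamma/32\}$ has probability at least $\frac14$,
by Markov's inequality and symmetry. On this event $M\le\e^{\gamma/64}\sqrt{MM^b}$.

The stochastic exponential of $(\pi+\pi^b)/2$ has mean one, which gives
\[
\E\big[\sqrt{MM^b}\,\e^{\|\pi-\pi^b\|^2/8}\big]\le1 .
\]
Write $\hat\pi=\pi/\|\pi\|$, and similarly $\hat\pi^b$. If $\|\pi\|^2\ge\gamma$ and
$\|\pi-\pi^b\|^2\le\gamma/4$, then $\langle\hat\pi,\hat\pi^b\rangle\ge\frac12$. Splitting according to the size
of $\|\pi-\pi^b\|$, and integrating also over $b$, we obtain
\begin{equation}\label{overlap}
\tfrac14w\le\e^{-\gamma/64}+2\e^{\gamma/64}\,
\E\big[\sqrt{MM^b}\,\one_{\{\|\pi\|^2\ge\gamma\}}\langle\hat\pi,\hat\pi^b\rangle\big].
\end{equation}

\smallskip\noindent{\it The sheared drift has little overlap with $S^+$.}
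On $D\times\R^d$ define the deterministic functions
\[
G_s(y)=\E\big[M\one_{\{\|\pi\|^2\ge\gamma\}}\hat\pi_s(y)^2\big]^{1/2},\qquad
H_s(y)=\E\big[M^0\hat\pi^0_s(y)^2\big]^{1/2}.
\]
Then $\|G\|\le1=\|H\|$. For fixed $b$ and $s\in D$, the pair $(M^b,\hat\pi^b_s(y))$ has the law of
$(M^0,\hat\pi^0_s(y-\sqrt a\,b))$. Apply the Cauchy-Schwarz inequality in $\xi$, and then average over $b$.
With $\tau=\gamma a/(64dm)$, the expectation in \eqref{overlap} is at most
\[
\langle G,H\star\rho(\tau,\cdot)\rangle\le\|G\star\rho(\tau,\cdot)\| .
\]
Since $G_s$ is supported in $S^+$, its Fourier transform is bounded by $|S^+|^{1/2}\|G_s\|_2$. The ball of
frequencies $\{|k|^2\le8dm/a\}$ has volume at most $(16\pi\e m/a)^{d/2}$. Outside it,
$\e^{-\tau|k|^2}\le\e^{-\gamma/8}$. By Plancherel's theorem,
\[
\|G\star\rho(\tau,\cdot)\|^2\le\e^{-\gamma/8}+\Big(\frac{4\e}{30\pi}\Big)^{d/2}
\le\e^{-\gamma/8}+\e^{-d}\le2\e^{-\gamma/8}.
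\]
Inserting this in \eqref{overlap} proves \eqref{bracket}.

\smallskip\noindent{\it Conclusion.}
Let $T=M_{r'}/M_r$. Since $T^2\e^{-\|\pi\|^2}$ is the stochastic exponential of $2\pi\one_D$, we have
$\int T\e^{-\|\pi\|^2}\dd\Q_S\le1$. For $0<x\le d$ it follows that
\begin{align*}
\Q_S(A\ge x)&\le\Q_S(\|\pi\|^2\ge x/4)+\Q_S(T\ge\e^{x/2},\ \|\pi\|^2<x/4)+\e^{x/2}\,\E[M_r\one_{\{A\ge x\}}]\\
&\le16\e^{-x/256}+\e^{-x/4}+\e^{-x/2}\le18\e^{-x/256}.
\end{align*}
Integrating this tail bound proves the lemma. Bridge mixtures and white noise are preserved by time reversal.
\end{proof}

\subsection{Meeting a replica on both sides.}
Fix the universal constants
\[
\theta=\frac1{30},\qquad N=\big\lceil900\cdot800\,\pi\e^3C_1^2\big\rceil,\qquad\delta=\frac1{132N}.
\]
In this subsection $[p,q]$ is an interval of length $u\ge50$, and we put
\[
a=\theta u,\qquad O=[p-a,q+a],\qquad\lambda=C_1\sqrt{du/(Nm)} .
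\]
We assume $O\subset[0,t]$. For small $m_1$ we have $\lambda\ge1$.

A \emph{left pair} $(D,J)$ and a \emph{right pair} $(D',J')$ for $[p,q]$ consist of subintervals of $[0,t]$ of
the following form:
\begin{align*}
D&=[p,p']\subset[p,p+\tfrac u3],& J&=[p',q'']\quad\text{with }q''\ge q+a;\\
D'&=[r,r']\subset[q-\tfrac u3,q],\quad|D'|\le\tfrac uN,& J'&=[p'',r]\quad\text{with }p''\le p-a .
\end{align*}
Inside $O$, the replica $Y^J$ depends only on the noise before $p'$, and $Y^{J'}$ only on the noise after $r$.
Let
\[
\Lambda(W)=W_{p-a}+\frac{r-p+a}{a}\,(W_p-W_{p-a})
\]
be the affine extrapolation of $W$ from $[p-a,p]$ to time $r$. Then $W_r-\Lambda(W)=\ell_f(W)$ for some $f$
supported in $[p-a,r]$ with $\sigma_f^2\le33u$.

\begin{lemma}\label{lem:swap}
Let $v$ be a unit vector that is a function of the noise outside $[p-a,r]$ and of auxiliary variables
independent of $(\xi,X,\mathsf U_J)$. If $m_1$ is small, then
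\[
\Q\big(X\text{ meets }Y^J\text{ on }D,\ \ |v\cdot(X_r-\Lambda(Y^J))|\ge\lambda\big)\le7\e^{-2\delta d}.
\]
\end{lemma}

\begin{proof}
Write $Y=Y^J$. Put $\mathcal W=\{W:|v\cdot\ell_f(W)|\ge\lambda\}$ and
$\mathcal A=\{\mu(\mathcal W)\le\e^{-1/m}\}$. The exponential Markov inequality under $\mu$, followed by
\eqref{subg} with $b=\pm\lambda v/(33u)$, gives
\[
\E_\Q[\mu(\mathcal W)^m]\le2\e^{-m\lambda^2/(66u)}\le2\e^{-2\delta d}.
\]
So $\Q(\mathcal A^c)\le2\e\cdot\e^{-2\delta d}$, while $\Q(\mathcal A,X\in\mathcal W)\le\e^{-1/m}$. We shall
reduce the event of the lemma to $\{X\in\mathcal W\}$ by exchanging the pasts of $X$ and $Y$ where they meet.

For each of the at most $2t/m^2$ times $s\in D\cap(p+m^2\mathbb Z)$, let
\[
\mathcal E_s=\mathcal A\cap\big\{|X_s-Y_s|\le2,\ \ |X_{s+1}-Y_{s+1}|\le m^{-3/4},\ \
|v\cdot(X_r-\Lambda(Y))|\ge\lambda\big\}.
\]
Apply \eqref{osc} with $x=m^{-1/4}$ to $X$ and $Y$, on the intervals $[s,s+m^2]$ and $[s,s+1]$. For small $m$
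this shows that the event of the lemma is contained in $\mathcal A^c\cup\bigcup_s\mathcal E_s$, up to an event
of probability at most $8tm^{-2}\exp\{-m^{-1/4}\}$.

Fix $s$, and realize $Y$ in two stages. Take as reference measure the law of two white noises $\xi,\xi'$, equal
outside $J$ and independent inside, times $\sP\otimes\sP$. Under $\Q$, the density of $(\xi,\xi',X,Y)$ is
\[
\frac{Z(\xi)^{m-1}\,\Phi_{[0,t]}(X;\xi)\ Z(\xi')^{m-1}\,\Phi_{[0,t]}(Y;\xi')}{\E[Z^m]\ \E[Z^m|\cG_J]} .
\]
Let $\Q^\circ$ be the probability measure obtained by deleting $\Phi_{[s,s+1]}$ from all six factors. Under
$\Q^\circ$ the noises in $[s,s+1]$ are white, and independent of $X$, $Y$ and the remaining noise. The ratio of
each factor to its modified version is obtained from lognormal variables $\Phi_{[s,s+1]}(W)$ by averaging and
by taking powers in $[-1,1]$. By the inequalities of Jensen and H\"older, $\dd\Q/\dd\Q^\circ$ and its inverse
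therefore have second moments at most $C'$ under $\Q^\circ$. Hence
\begin{equation}\label{compare}
\Q(\cdot)\le C'\,\Q^\circ(\cdot)^{1/2},\qquad\Q^\circ(\cdot)\le C'\,\Q(\cdot)^{1/2}.
\end{equation}

Under $\Q^\circ$, condition on the noises and integrate out the two paths on $(s,s+1)$. Since $\sP$ is Markov
and $\xi=\xi'$ before time $s$, the paths $X$ and $Y$ carry the same weight function on $[0,s]$. Exchanging
them on $[0,s]$ thus changes the joint density only through two heat kernels, and
\[
\frac{\rho(1,X_{s+1}-X_s)\,\rho(1,Y_{s+1}-Y_s)}{\rho(1,X_{s+1}-Y_s)\,\rho(1,Y_{s+1}-X_s)}
=\e^{(X_s-Y_s)\cdot(X_{s+1}-Y_{s+1})}\le\e^{2m^{-3/4}}\quad\text{on }\mathcal E_s .
\]
Since $p\le s$ and $s+1\le r$, the exchange maps $\mathcal E_s$ into $\mathcal A\cap\{X\in\mathcal W\}$. Using
both halves of \eqref{compare},
\[
\Q(\mathcal E_s)\le C'\e^{m^{-3/4}}\,\Q(\mathcal A,X\in\mathcal W)^{1/4}\le C'\e^{m^{-3/4}-1/(4m)}.
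\]
Recall that $t\le m^{-1/\chi}$ and $m\le m_1$. For $m_1$ small in terms of $d,\beta,\phi$ only, all the terms
other than $\Q(\mathcal A^c)$ add up to at most $\e^{-d}$.
\end{proof}

\begin{lemma}\label{lem:two}
For each right pair $(D',J')$ there is a $\cG_{J'\cup O}$-measurable closed set $S$, with
$|S^+|\le(a/(30m))^{d/2}$, such that for every left pair $(D,J)$,
\[
\Q\big(\sL_O\le\delta d,\ \ X\text{ meets }Y^J\text{ on }D,\ \ X\text{ meets }Y^{J'}\text{ on }D',\ \
X(D')\not\subset S\big)\le6\e^{-\delta d/2}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda(Y^J)$ and $\eta=Y^{J'}_r$. Let $\nu_1$ and $\nu_2$ be their conditional laws given $\cG_O$
under $\IP$, that is, when the noise in $O$ is white. Under this conditional law $\Lambda$ and $\eta$ are
independent, because they use disjoint parts of the noise in $O$. Since $\eta$ does not use the noise in
$J'$, the measure $\nu_2$ is $\cG_{J'\cup O}$-measurable. With closed balls, define
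\[
S_0=\{z:\ \nu_2(B(z,8\lambda))\ge\e^{-d}\},\qquad S=\{z:\ \mathrm{dist}(z,S_0)\le3\lambda\}.
\]
A subset of $S_0$ with mutual distances larger than $16\lambda$ has at most $\e^d$ points. So $S^+$ is covered
by at most $\e^d$ balls of radius $20\lambda$, and by the choice of $N$,
\[
|S^+|\le\e^d\big(800\pi\e\lambda^2/d\big)^{d/2}\le\big(a/(30m)\big)^{d/2}.
\]

Let $\mathcal E$ be the event that $\sL_O\le\delta d$, that both meetings occur, and that $X$ and $Y^{J'}$ have
oscillation at most $\lambda$ on $D'$. On $\mathcal E$ we have $|X_s-\eta|\le3\lambda$ for all $s\in D'$. By
\eqref{osc} the oscillation bounds fail with probability at most $2\e^{-d}$. It therefore suffices to show
that
\[
w=\Q(\mathcal E,\ \eta\notin S_0\,|\,\cG_O)
\]
satisfies $\E_\Q w\le4\e^{-\delta d/2}$.

Given $\cG_O$, the $\Q$-law of $(\Lambda,\eta)$ restricted to $\mathcal E\cap\{\eta\notin S_0\}$ has a density
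$g\le\e^{\delta d}$ with respect to $\nu_1\otimes\nu_2$. By the Cauchy-Schwarz inequality,
\[
w^2\le\iiint g(y,z)\,g(y,z')\ \nu_1(\mathrm dy)\,\nu_2(\mathrm dz)\,\nu_2(\mathrm dz').
\]
The region $|z-z'|\le8\lambda$ contributes at most $\e^{\delta d-d}$, since $g(y,z)=0$ for $z\in S_0$.
Elsewhere, let $v(z,z')=(z-z')/|z-z'|$, with an arbitrary unit value on the diagonal. One of
$|v\cdot(z-y)|$ and $|v\cdot(z'-y)|$ is then at least $4\lambda$. By symmetry, and bounding one factor $g$ by
$\e^{\delta d}$,
\[
w^2\le\e^{\delta d-d}+2\e^{\delta d}\int\Q\big(\mathcal E,\ |v(\eta,z')\cdot(\eta-\Lambda)|\ge4\lambda\ \big|\
\cG_O\big)\,\nu_2(\mathrm dz').
\]
On the last event $|v\cdot(X_r-\Lambda)|\ge\lambda$. Sample $z'$ from $\nu_2$ using a new auxiliary variable.
Since $J'\supset[p-a,r]$, the vector $v(\eta,z')$ satisfies the assumption of Lemma \ref{lem:swap}. Hence
$\E_\Q w^2\le\e^{\delta d-d}+14\e^{-\delta d}\le16\e^{-\delta d}$.
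\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:key}.}
Write $K=\delta d$. By Lemma \ref{lem:base}, $P_0\le3\e^{-d}$. Let $k\ge1$ and $n=k-1$, and let $I$ be a bulk
interval with $(\frac{10}7)^nt_0<|I|\le(\frac{10}7)^kt_0$. By Lemma \ref{lem:han},
\begin{equation}\label{half}
\Q(\sL_I>K)\le\e^{-K/3}+2\max\Q(\sL_{I_0}>K/3),
\end{equation}
where the maximum is over the two halves $I_0$ of $I$. Fix one of them.

\medskip\noindent{\it Trimming.}
To each word in $\{\mathsf l,\mathsf r\}^n$ we attach intervals $I_j=[p_j,q_j]$ of length $u_j$, for
$0\le j\le n$, by setting
\[
I_{j+1}=\begin{cases}[\,p_j+u_j/3,\ q_j+\theta u_j\,]&\text{if step $j$ is }\mathsf l,\\
[\,p_j-\theta u_j,\ q_j-u_j/3\,]&\text{if step $j$ is }\mathsf r.\end{cases}
\]
Then $u_j=(\frac7{10})^ju_0$, so $u_n\in(t_0/2,t_0]$. Put $O_j=[p_j-\theta u_j,q_j+\theta u_j]$ for $j<n$. This
interval depends only on the first $j$ steps. It lies within distance $|I|/18$ of $I$ and has length
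$\frac8{15}(\frac7{10})^j|I|$. So it is a bulk interval, and $\Q(\sL_{O_j}>K)\le P_{n-j}$.

The intervals $I_j$ are not nested. We therefore let $J_j=[\bar p_j,\bar q_j]$ be the smallest interval that
contains $I_j,\dots,I_n$. Since $\theta\sum_{i>j}u_i<u_j/12$, later steps undo only a small part of step $j$.
More precisely:
\begin{itemize}
\item if step $j$ is $\mathsf l$, then $\bar p_j=p_j$, \ $\bar p_{j+1}-p_j\in[u_j/4,u_j/3]$, and
$\bar q_j=\bar q_{j+1}\ge q_j+\theta u_j$;
\item if step $j$ is $\mathsf r$, then $\bar q_j=q_j$, \ $q_j-\bar q_{j+1}\in[u_j/4,u_j/3]$, and
$\bar p_j=\bar p_{j+1}\le p_j-\theta u_j$.
\end{itemize}
In the first case we pass from $J_j$ to $J_{j+1}$ by removing the single piece $[p_j,\bar p_{j+1}]$. In the
second case we divide $[\bar q_{j+1},q_j]$ into $N$ equal pieces, and remove them one by one from the right.
Each piece $D$, together with the interval that remains just after its removal, forms a left pair or a right
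pair for $I_j$, respectively.

Let $Y_D$ be the replica of that remaining interval, and let $A_D$ be the decrease of $\sL$ caused by removing
$D$. For a right piece, let $S_D$ be the set given by Lemma \ref{lem:two}. For each word,
\begin{equation}\label{telescope}
\sum_DA_D=\sL_{J_0}-\sL_{I_n}.
\end{equation}
Call a piece \emph{free} if $X$ does not meet $Y_D$ on $D$. Call a right piece \emph{trapped} if
$X(D)\subset S_D$.

\medskip\noindent{\it Choice of the word.}
Let $\mathcal B$ be the event that one of the following occurs.
\begin{enumerate}
\item $\sL_{O_j}>K$ for some word and some $j<n$.
\item The event of Lemma \ref{lem:two} occurs, for some $j<n$, with a left pair and a right pair taken from
step $j$ of two words that have the same first $j$ steps.
\item $\sL_{I_n}>1$ or $\sL_{I_0}\ge\sL_{J_0}+K/12$ for some word.
\end{enumerate}
By Lemmas \ref{lem:han}, \ref{lem:base} and \ref{lem:two},
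\begin{equation}\label{bad}
\Q(\mathcal B)\le\sum_{j<n}2^jP_{n-j}+6nN4^n\e^{-K/2}+2^n\big(3\e^{-d}+\e^{-K/12}\big).
\end{equation}

Outside $\mathcal B$ there is a word all of whose pieces are free or trapped. To see this, suppose that the
first $j$ steps have been chosen. If the piece of step $j$ is free for every continuation that starts with
$\mathsf l$, choose $\mathsf l$. Otherwise $X$ meets the replica of one such left pair. Since (1) and (2) fail,
every piece of step $j$ is then free or trapped, for every continuation that starts with $\mathsf r$. In this
case choose $\mathsf r$.

If in addition $\sL_{I_0}>K/3$, then \eqref{telescope} and the failure of (3) show that this word has
$\sum_DA_D\ge K/4-1\ge K/5$, for large $d$.

\medskip\noindent{\it Summing the losses.}
Fix a word, and fix a labelling of its pieces as free or trapped. There are at most $2^{(N+1)n}$ choices. Let
$\mathcal E$ be the event that each piece has the property named by its label. We sort the pieces into $2N+1$
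classes. The pieces labelled free form one class. Those labelled trapped are sorted by their position among
the $N$ pieces of their step, and by the parity of the number of earlier $\mathsf r$-steps. We claim that for
each class $\mathcal C$,
\begin{equation}\label{class}
\E_\Q\Big[\one_{\mathcal E}\prod_{D\in\mathcal C}\omega_D\Big]\le20^n,\qquad
\omega_D=\begin{cases}\e^{A_D}&\text{in the free class},\\ \e^{((A_D)_+\wedge d)/512}&\text{in the other classes}.\end{cases}
\end{equation}
Let $Z_{\mathcal C}$ be the contribution to $Z$ of the paths that satisfy the constraints of the pieces in
$\mathcal C$. Since $Z_{\mathcal C}/Z\le(Z_{\mathcal C}/Z)^m$, the expectation in \eqref{class} is at most
\[
\E\Big[Z_{\mathcal C}^m\prod_{D\in\mathcal C}\omega_D\Big]\Big/\E[Z^m].
\]
We eliminate the pieces of $\mathcal C$ one at a time, starting with the one that was removed last.

Consider first the free class. The replicas and the factors $\omega$ of the earlier pieces depend only on the
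noise outside the interval from which the last piece was removed, and on their own auxiliary variables. So
Lemma \ref{lem:BK} eliminates the last constraint and the last factor at no cost.

Consider next a trapped class, and let its last piece $D$ belong to step $j$. Put
$\widehat O=[\bar p_j,q_j+\theta u_j]$. The piece $D$ is at distance at least $\theta u_j$ from both ends of
$\widehat O$, and $S_D$ is $\cG_{\widehat O}$-measurable by Lemma \ref{lem:two}. If an earlier piece of the
class belongs to step $j''$, then by parity there is an $\mathsf r$-step $j'$ with $j''<j'<j$. Hence
\[
q_j+\theta u_j\le q_{j'}-u_{j'}/4+\theta u_j\le q_{j'}\le\bar q_{j''+1},
\]
so that $\widehat O\subset J_{j''+1}$. The earlier pieces thus lie outside the interior of $\widehat O$, and
their sets $S$ and factors $\omega$ are $\cG_{\widehat O}$-measurable. Given $\cG_{\widehat O}$, the partition
function with the earlier constraints is a constant times that of a bridge mixture on $\widehat O$. Finally,
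if $D=[r,r']$, then
\[
\e^{A_D}=\E\big[Z^m\big|\cG_{[\bar p_j,r]}\big]\Big/\E\big[Z^m\big|\cG_{[\bar p_j,r']}\big].
\]
So the time-reversed form of Lemma \ref{lem:small} applies conditionally on $\cG_{\widehat O}$, with
$a=\theta u_j$. It eliminates $D$ at the cost of a factor $20$. This proves \eqref{class}.

If $\sum_DA_D\ge K/5$, then the sum over some class is at least $x=K/(10N+5)$. Since $x\le d$, the product of
the $\omega_D$ over that class is at least $\e^{x/512}$. By \eqref{class} and Markov's inequality,
\[
\Q\big(\sL_{I_0}>K/3,\ \mathcal B^c\big)\le2^{(N+1)n}(2N+1)\,20^n\,\e^{-x/512}.
\]
Combine this with \eqref{half} and \eqref{bad}. With $c_2=\delta/(512(10N+5))$ and a universal $C\ge3$, we get
\[
\Q(\sL_I>K)\le C^k\e^{-c_2d}+2\sum_{j=0}^{k-2}2^jP_{k-1-j}.
\]
By induction on $k$, $P_k\le C_2^{\,k+1}\e^{-c_2d}$ with $C_2=\max\{2C,8\}$. This proves Proposition
\ref{prop:key}, and with it Proposition \ref{prop:main} and Theorems \ref{th:h}--\ref{th:wander}. \qed

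\begin{thebibliography}{99}\small

\bibitem{AZ} K. S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed
polymers, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{AB} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage
percolation, arXiv:2610.42124.

\bibitem{BL} Y. Bakhtin and L. Li, Thermodynamic limit for directed polymers and stationary solutions of the
Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: breaking
the $n/\log n$ variance barrier, arXiv:2604.01214.

\bibitem{BK} G. Ben Arous and P. Kivimae, Wandering exponents and the free energy of the high-dimensional
elastic polymer, arXiv:2605.05631.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance,
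\emph{Ann. Probab.} 31 (2003).

\bibitem{CGMMP} C. Castellano, A. Gabrielli, M. Marsili, M. A. Mu\~noz and L. Pietronero, High dimensional
behavior of the Kardar-Parisi-Zhang growth dynamics, \emph{Phys. Rev. E} 58 (1998).

\bibitem{Chen} W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications
in spin glasses, arXiv:2311.08351.

\bibitem{CM} F. Colaiori and M. A. Moore, Upper critical dimension, dynamic exponent, and scaling functions in
the mode-coupling theory for the Kardar-Parisi-Zhang equation, \emph{Phys. Rev. Lett.} 86 (2001).

\bibitem{CCM} F. Comets, C. Cosco and C. Mukherjee, Space-time fluctuation of the Kardar-Parisi-Zhang equation
in $d\ge3$ and the Gaussian free field, arXiv:1905.03200.

\bibitem{CNN} C. Cosco, S. Nakajima and M. Nakashima, Law of large numbers and fluctuations in the sub-critical
and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$, arXiv:2005.12689.

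\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves,
\emph{J. Stat. Phys.} 51 (1988).

\bibitem{DGRZ} A. Dunlap, Y. Gu, L. Ryzhik and O. Zeitouni, Fluctuations of the solutions to the KPZ equation
in dimensions three and higher, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{GHZ} S. Ganguly, M. Hegde and L. Zhang, van den Berg-Kesten--type correlation inequalities for
disjoint polymers in the KPZ universality class, arXiv:2512.17823.

\bibitem{J} S. Junk, Fluctuations of partition functions of directed polymers in weak disorder beyond the
$L^2$-phase, arXiv:2202.02907.

\bibitem{JL} S. Junk and H. Lacoin, The tail distribution of the partition function for directed polymers in
the weak disorder phase, arXiv:2405.04335.

\bibitem{K} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces,
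\emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{KK} J. M. Kim and J. M. Kosterlitz, Growth in a restricted solid-on-solid model,
\emph{Phys. Rev. Lett.} 62 (1989).

\bibitem{LK} M. L\"assig and H. Kinzelbach, Upper critical dimension of the Kardar-Parisi-Zhang equation,
\emph{Phys. Rev. Lett.} 78 (1997).

\bibitem{LZ} D. Lygkonis and N. Zygouras, Edwards-Wilkinson fluctuations for the directed polymer in the full
$L^2$-regime for dimensions $d\ge3$, arXiv:2005.12706.

\bibitem{MU} J. Magnen and J. Unterberger, The scaling limit of the KPZ equation in space dimension 3 and
higher, \emph{J. Stat. Phys.} 171 (2018).

\bibitem{M} O. Mejane, Upper bound of a volume exponent for directed polymers in a random environment,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).

\bibitem{MSZ} C. Mukherjee, A. Shamov and O. Zeitouni, Weak and strong disorder for the stochastic heat
equation and continuous directed polymers in $d\ge3$, \emph{Electron. Commun. Probab.} 21 (2016).

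\bibitem{N} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80
(1958).

\bibitem{V} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{WK} D. E. Wolf and J. Kert\'esz, Surface width exponents for three- and four-dimensional Eden growth,
\emph{Europhys. Lett.} 4 (1987).

\end{thebibliography}

\end{document}
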